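\documentclass[a4paper,11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}

\newcommand{\eps}{\varepsilon}
\newcommand{\Ot}{\tilde{O}}
\newcommand{\List}{\textnormal{\textsc{List}}}
\newcommand{\Find}{\textnormal{\textsc{Find}}}
\newcommand{\Search}{\textnormal{\textsc{Search}}}

\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{conjecture}{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\title{On the Equivalence of Dynamic Maximum Matching and\\
Online Matrix-Vector Multiplication}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Dahlgaard [ICALP'16] proved that the online matrix-vector (OMv) conjecture
excludes incremental and decremental maximum bipartite matching with amortized
update time $O(n^{1-\eps})$ and query time $O(n^{2-\eps})$. We strengthen this
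theorem to an equivalence: the lower bound holds \emph{if and only if} the OMv
conjecture does. More precisely:
\begin{itemize}
\item If the conjecture is false, then a \emph{fully dynamic} bipartite graph
can be maintained with update time $\Ot(n^{3/4})$ so that an exact maximum
matching can be reported in amortized time $O(n^{2-\delta})$, for some
$\delta>0$. A related equivalence was known for approximate vertex cover (Liu
[FOCS'24]).
\item If the conjecture is false, then a maximum matching of a general graph,
or a maximum flow of a unit-capacity directed graph, can be kept up to date
after every insertion in total time $O(n^{3-\delta})$. Without any assumption
we obtain total time $n^3/2^{\Omega(\log^{1/4}n)}$.
\item Under the $k$-Cycle hypothesis, partially dynamic matching and
unit-capacity flow need $m^{1-o(1)}$ amortized time per operation in sparse
graphs, where the known bound from OMv is $m^{1/2-o(1)}$.
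\end{itemize}
\end{abstract}

\section{Introduction}
A conditional lower bound transfers the presumed hardness of one problem to
another. Such bounds account for most of what we know about the limits of
dynamic graph algorithms, and many of them start from the OMv conjecture of
Henzinger, Krinninger, Nanongkai and Saranurak~\cite{HKNS15}. A reduction in
one direction, however, says nothing once its hypothesis fails. This has become
a practical concern: Alman and Vassilevska Williams~\cite{AV26} have refuted
the 3SUM and APSP hypotheses, and refutations of the exponential time
hypothesis have been announced (see the discussion in~\cite{Ko26}). An
equivalence is informative whichever way the hypothesis is resolved.

We consider exact maximum matching, for which the standard lower bound is due
to Dahlgaard~\cite[Theorem~1]{Dah16}. It states that, under the OMv conjecture,
the size of a maximum bipartite matching cannot be maintained under insertions
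alone, or under deletions alone, with amortized update time $O(n^{1-\eps})$ and
query time $O(n^{2-\eps})$. We prove the converse.

\subsection{Difficulties of a converse}
Dahlgaard's hard instances only need augmenting paths of constant length, so
matching looks much harder than OMv. A fast OMv algorithm saves a small
polynomial factor on one matrix-vector product, and hence we can afford about
$n^{\eps}$ products per query. One augmenting path may have $\Omega(n)$ steps,
each depending on the previous one. The products are Boolean, so they do not
count neighbors and cannot be corrected by subtraction when nodes leave a set.
Finally, $n$ deletions may destroy the entire matching, and we must then find a
new one in less time than it takes to read the graph.

\subsection{Bounds under the weakest assumption}
The closest earlier work is by Liu~\cite{Liu24}. He proved that fully dynamic
$(1+\gamma)$-approximate bipartite vertex cover has update time
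$n^{1-\Omega(1)}\gamma^{-O(1)}$ exactly when the OMv conjecture fails, and he
related approximate matching to an approximate variant of OMv. The dependence
on $\gamma$ prevents these results from reaching exact solutions. Hu and
Polak~\cite{HP24} proved that several non-Boolean online products are
equivalent to OMv. We know of no earlier equivalence for exact matching or
flow.

\subsection{Our results}
Our main theorem is the following. The implications from (b) and (c) to (a) are
Dahlgaard's theorem.

\begin{theorem}\label{thm:main}
The following are equivalent, where each of (b)--(f) asserts the existence of
an algorithm for some $\eps>0$.
\begin{enumerate}
\item[(a)] The OMv conjecture is false.
\item[(b)] The size of a maximum bipartite matching can be maintained under
edge insertions with amortized update time $O(n^{1-\eps})$ and query time
$O(n^{2-\eps})$.
\item[(c)] The same holds under edge deletions.
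\item[(d)] The same holds under both insertions and deletions, and each query
returns a maximum matching.
\item[(e)] A maximum matching of a general graph can be maintained after every
edge insertion in total time $O(n^{3-\eps})$.
\item[(f)] A maximum $st$ flow of a simple unit-capacity directed graph can be
maintained after every arc insertion in total time $O(n^{3-\eps})$.
\end{enumerate}
\end{theorem}
In particular, every assumption that implies Dahlgaard's bound also implies the
OMv conjecture. We now state the quantitative results behind
Theorem~\ref{thm:main}.

\subparagraph*{Incremental matching and flow}
Augmenting path algorithms maintain a maximum matching or a unit-capacity
maximum flow under insertions in total time $O(mn)$; see Gupta and
Khan~\cite{GK18}. On dense graphs this meets the bound of~\cite{Dah16}.

\begin{theorem}\label{thm:inc}
If OMv can be solved in time $O(n^{3-\eps})$, then the problems in (e) and (f)
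can be solved in total time $\Ot(n^{3-\eps^2/48})$.
\end{theorem}
The main new tool is a data structure that finds a neighbor of a given node in
a changing set of nodes, in truly sublinear amortized time, using only Boolean
products. It speeds up a graph search regardless of the depth of the search.

\subparagraph*{Fully dynamic bipartite matching}
Algebraic algorithms maintain the size of a maximum matching with update time
$O(n^{1.407})$~\cite{San07,BNS19}. If updates must take sublinear time, one can
instead recompute a bipartite matching at every query in time
$\Ot(m+n^{1.5})$~\cite{BLN20}, which is $\Ot(n^2)$ on dense graphs.

\begin{theorem}\label{thm:full}
If OMv can be solved in time $O(n^{3-\eps})$, then a bipartite graph can be
maintained under edge insertions and deletions in amortized time $\Ot(n^{3/4})$
per update, so that a maximum matching can be reported in amortized time
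$\Ot(n^{2-\eps^4/2160})$.
\end{theorem}
For the proof we give a matching algorithm that accesses the graph only through
the data structure above. Its plan comes from the combinatorial flow algorithms
of Bernstein, Blikstad, Saranurak and Tu~\cite{BBST24} and of Bernstein,
Blikstad, Li, Saranurak and Tu~\cite{BBLST25}. From them we take weighted
relabeling, the bottom-up expander hierarchy, and the use of low-capacity
shortcuts. Inspecting an arc less often when it is long in a node order goes
back to work on decremental shortest paths~\cite{BPW20}. We also use
multiplicative weights~\cite{GK07}, as Chuzhoy and Khanna~\cite{CK24} do for
matching, and the cut-matching game~\cite{KRV09,Lou10}. Since the cited
algorithms read the whole graph, we prove the versions we need from scratch.

Our reductions lose only polylogarithmic factors, so they also apply to the OMv
algorithm of Larsen and Williams~\cite{LW17}.

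\begin{corollary}\label{cor:uncond}
Unconditionally, the problems in (e) and (f) can be solved in total time
$n^3/2^{\Omega(\log^{1/4}n)}$, and the problem in (d) can be solved with update
time $\Ot(n^{3/4})$ and query time $n^2/2^{\Omega(\log^{1/16}n)}$.
\end{corollary}

\subparagraph*{Sparse graphs}
For matching in sparse graphs, OMv is only known to give a bound of
$m^{1/2-o(1)}$ per operation~\cite{HKNS15,Dah16}. The bound of $m^{1-o(1)}$ for
flow in~\cite{Dah16} uses large capacities and SETH. Saranurak and
Wang~\cite{SW26} obtain that bound in dense capacitated graphs for
combinatorial algorithms, under the combinatorial $4$-clique hypothesis, and
ask about unit-capacity multigraphs. We observe that Dahlgaard's gadget
combines with the $k$-Cycle hypothesis, which was used for partially dynamic
shortest paths in~\cite{PVW20}.

\begin{theorem}\label{thm:sparse}
Under the $k$-Cycle hypothesis, for every $\eps>0$, no incremental or
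decremental algorithm for the size of a maximum bipartite matching has
amortized time $O(n^{1-\eps})$ per operation on graphs with $O(n)$ edges. The
same holds for the maximum $st$ flow value in simple unit-capacity directed
graphs.
\end{theorem}

\subsection{A note on the model and on what remains open}
All algorithms are randomized word-RAM algorithms. Our guarantees hold with
high probability over polynomially many operations. Update time $u$ and query
time $t$ mean total time $O(mu+qt)$, where $q$ is the number of queries and $m$
counts the initial edges and the updates. No further preprocessing is needed.
We have not optimized the exponents.

We do not know how to base Theorem~\ref{thm:sparse} on OMv. Under deletions,
our converse covers bipartite graphs in the update and query model of
Dahlgaard's theorem. It does not cover general graphs, and it does not give
subcubic total time when a query follows every deletion.

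\section{Preliminaries}

\subparagraph*{Notation}
Graphs and paths are simple, and matrices are Boolean unless stated otherwise.
We write $\mu(G)$ for the size of a maximum matching. The input graph has $n$
nodes. Both $\Ot$ and ``with high probability'' refer to this $n$, also when we
work with smaller matrices. A column $v$ is a \emph{neighbor} of a row $u$ of
$A$ if $A[u,v]=1$.

\subparagraph*{Online matrix-vector multiplication}
\begin{definition}[OMv \cite{HKNS15}]
The input is an $N\times N$ matrix $A$, followed by $N$ vectors. The Boolean
product of $A$ with each vector must be returned before the next one is given.
\end{definition}

\begin{conjecture}[\cite{HKNS15}]
For no $\eps>0$ can OMv be solved in total time $O(N^{3-\eps})$ with error
probability at most $1/3$.
\end{conjecture}
The conjecture implies the same statement for OuMv, in which $N$ pairs $(u,v)$
arrive and only the bit $u^TAv$ is required for each~\cite{HKNS15}.

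For the rest of the paper fix an OMv algorithm with running time $O(N^3/g(N))$,
where $g$ is nondecreasing and $1\le g(N)\le N$. For an integer $\beta\ge1$ let
$b=b(\beta)=\lfloor g(\beta)^{1/2}\rfloor$ and
$h=h(\beta)=\lfloor g(b)^{1/3}\rfloor$, so that
\begin{equation}\label{eq:par}
 h^3\le g(b)\le b \qquad\text{and}\qquad b^2\le g(\beta)\le\beta .
\end{equation}
We use two choices of $\beta$:
\[
 \beta_1=\lfloor n^{1/4}\rfloor,\quad h_1=h(\beta_1),\qquad
 \beta_0=\lfloor h_1^{1/15}\rfloor,\quad h_0=h(\beta_0).
\]
We will prove Theorem~\ref{thm:inc} with total time $\Ot(n^3/\sqrt{h_1})$ and
Theorem~\ref{thm:full} with query time $\Ot(n^2/h_0)$. For $g(N)=N^\eps$ we
have $h(\beta)=\Theta(\beta^{\eps^2/6})$, which gives the stated exponents.
Larsen and Williams~\cite{LW17} achieve $g(N)=2^{\Omega(\sqrt{\log N})}$. Then
$h(\beta)=2^{\Omega(\log^{1/4}\beta)}$, which gives Corollary~\ref{cor:uncond}.

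We run $O(\log n)$ copies of the OMv algorithm and take majorities. It does no
harm that our vectors depend on earlier answers: correct answers are unique, so
we may fix all other random choices and take a union bound over the execution
in which all answers are correct. The OMv algorithm enters only through the
following standard blocking argument (cf.~\cite{HKNS15,Liu24}).

\begin{lemma}\label{lem:list}
Let $1\le b\le N$. An $N\times N$ matrix can be set up in time $\Ot(N^2b)$ so
that an entry can be changed in amortized time $\Ot(b^3)$, and $\List_b(U,W)$,
which returns all $k$ ones in $U\times W$, takes amortized time
$\Ot(N^2/g(b)+kb)$. The zero matrix needs no set-up.
\end{lemma}
\begin{proof}
Divide the matrix into $b\times b$ blocks, and run OMv on every block that has
ever contained a one. Start a new run when the block changes or its current run
has received $b$ vectors. A run costs $\Ot(b^3/g(b))$, which we charge to the
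set-up, to the change, or to the $b$ vectors of the preceding run. For
$\List_b$, multiply each block by its part of the indicator vector of $W$.
Whenever a row of $U$ gets the answer $1$ in a block, scan its $b$ entries in
that block.
\end{proof}
A matrix is \emph{$\beta$-prepared} if it has the structures for both
$\List_{b(\beta)}$ and $\List_\beta$.

\subparagraph*{Cycle detection}
\begin{conjecture}[$k$-Cycle hypothesis \cite{LVW18,AHR19}]
For every $\eps>0$ there is a $k$ such that a $k$-cycle in a directed graph
with $m$ arcs cannot be detected in time $O(m^{2-\eps})$.
\end{conjecture}

\section{Finding witnesses}
A \emph{witness oracle} for an $N\times N$ matrix starts with a set $W$ of
columns. It supports deletions from $W$ and the operation $\Find(u)$, which
returns a neighbor of the row $u$ in $W$ or reports that there is none. The
matrix does not change during the life of an oracle.

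Rows with many neighbors in $W$ can be handled by sampling. Rows with few
neighbors can have them listed, but we can only afford this in large batches.
The difficulty lies in the rows that are waiting for the next batch. As there
are few of them, we can try to give each one its own private columns, whose
deletion will pay for scanning the row.

Let the matrix be $\beta$-prepared with $\beta^4\le N$, and put $b=b(\beta)$,
$h=h(\beta)$ and $\Delta=N/(bh)\ge1$. The \emph{degree} of a row is its number
of neighbors in the current $W$. Each row is \emph{heavy}, \emph{pending} or
\emph{listed}, and at first all rows are heavy. A \emph{stage} lasts for
$\lceil\Delta\rceil$ deletions and begins as follows.
\begin{enumerate}
\item Estimate the degree of every heavy row to within $\pm\Delta$ from
$\Ot((bh)^2)$ random columns. If the estimate is at most $4\Delta$, the row
becomes pending.
\item If more than $N/h^2$ rows are pending, call $\List_b$ on these rows and
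$W$. They store their neighbors and become listed.
\item Let $P=\emptyset$ and consider the pending rows in turn. For a row $u$,
draw $\Theta(\beta^2\log n)$ random columns. If they include a neighbor of $u$
in $W\setminus P$, add one such neighbor to $P$ as a \emph{private} column of
$u$ and repeat. Stop when $u$ has $h$ private columns, and call it \emph{rich},
or when a draw fails, and call it \emph{poor}.
\item Call $\List_\beta$ on the poor rows and $W\setminus P$, and store the
resulting lists.
\end{enumerate}
To answer $\Find(u)$ for a heavy row, sample columns until a neighbor in $W$
appears. For a listed row, scan its list. For a poor row, scan its list and
$P$. For a rich row, return a private column that is still in $W$. If none is
left, scan the whole row, store its neighbors in $W$, and make it listed.

\begin{lemma}\label{lem:oracle}
On a $\beta$-prepared $N\times N$ matrix with $\beta^4\le N$, a witness oracle
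with $t$ calls to $\Find$ takes total time $\Ot((N+t)N/h(\beta))$. The oracle
accesses the matrix only through single entries and the two $\List$ operations.
\end{lemma}
\begin{proof}
The answers are correct because $W$ only shrinks. With high probability, heavy
rows have degree at least $\Delta$ throughout a stage, all other rows have
degree at most $5\Delta$, and poor rows have at most $N/\beta^2$ neighbors in
$W\setminus P$. Also $|P|\le h\cdot N/h^2=N/h$. So apart from scans of whole
rows, a $\Find$ takes time $\Ot(N/h)$.

A whole row is scanned only after its $h$ private columns have been deleted in
the current stage. In a stage, a column is private to at most one row. Hence
there are at most $N/h$ such scans, of total cost $O(N^2/h)$.

A row becomes listed only once. Step~2 therefore makes at most $h^2$ calls,
with total output at most $5\Delta N$. By~\eqref{eq:par} they cost
$\Ot(h^2N^2/g(b)+b\Delta N)=\Ot(N^2/h)$. The other three steps cost
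\[
 \Ot\bigl(N\beta^2+N^2/g(\beta)+\beta\cdot N^2/\beta^2\bigr)=\Ot(N^2/b^2)
\]
per stage. There are at most $bh+1$ stages, and $bh/b^2\le1/h$.
\end{proof}

\begin{lemma}\label{lem:insert}
If columns may also be inserted into $W$, then $t$ operations take total time
$\Ot((N+t)N/\sqrt{h(\beta)})$.
\end{lemma}
\begin{proof}
Keep inserted columns in a buffer that every $\Find$ scans. When the buffer
reaches size $N/\sqrt h$, empty it and start a new oracle on the current $W$.
There are at most $t\sqrt h/N$ restarts, each adding $\Ot(N^2/h)$ to the bound
of Lemma~\ref{lem:oracle}.
\end{proof}

\section{Incremental maximum matching and flow}
We use Edmonds' search for an augmenting path~\cite{Edm65,Tar83}. It labels the
nodes \emph{even}, \emph{odd} or \emph{unreached}, and partitions the even
nodes into blossoms. At first the free nodes are even and the others are
unreached. An edge is \emph{useful} if it joins an even node to an unreached
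node, or joins even nodes in different blossoms. Useful edges may be processed
in any order. Each one grows the search forest, merges blossoms, or yields an
augmenting path. If no edge is useful, the matching is maximum. During one
search even nodes stay even, the unreached set shrinks, and blossoms only
merge. A search processes $O(n)$ edges and takes time $\Ot(n)$ apart from
finding them.

A \emph{phase} is one search. It is suspended while no edge is useful, and it
ends with an augmentation, after which the next phase starts at once. We keep
the adjacency matrix from the start of the phase $\beta_1$-prepared. Edges
inserted during the phase are \emph{recent}. They are kept in adjacency lists
and written into the matrix when the phase ends.

Name each blossom by one of its nodes. In a merge the largest blossom keeps its
name, so a node is renamed $O(\log n)$ times. Using Lemma~\ref{lem:insert},
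keep one oracle for the unreached nodes. For every bit position $i$ and
$c\in\{0,1\}$, keep one more for the even nodes whose blossom name has $i$th
bit $c$. Distinct names differ in some bit, so $O(\log n)$ calls to $\Find$
locate a useful matrix edge at a given even node, if there is one.

A node enters a queue when it becomes even. When it leaves the queue, we check
each of its recent edges, process those that are useful, and then process
useful matrix edges at the node until none remains. We also check each edge on
insertion, and then empty the queue.

\begin{lemma}\label{lem:queue}
Whenever the queue has been emptied, the matching is maximum.
\end{lemma}
\begin{proof}
Suppose that $uv$ is useful. Consider the latest of the following events: the
insertion of $uv$, and the handling of an endpoint as it leaves the queue.
Every endpoint that is now even was already even then. An endpoint that is now
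unreached was unreached then, and blossoms that are now distinct were distinct
then. So $uv$ was useful throughout that event and would have been processed,
after which it is no longer useful.
\end{proof}

There are at most $n/2+1$ phases, each with $\Ot(n)$ oracle operations. Every
edge is checked $O(1)$ times as a recent edge and costs $\Ot(n^{3/4})$ to write
into the matrix. The total time is
$\Ot(n^3/\sqrt{h_1}+n^{11/4})=\Ot(n^3/\sqrt{h_1})$.

For maximum flow we use the same scheme on the adjacency matrix of the residual
graph. A phase is now an ordinary search from $s$, with one oracle for the
unreached nodes, and it ends when $t$ is reached. An augmentation changes
$O(n)$ entries. The flow value is less than $n$, so there are at most $n$
phases and $O(n^2)$ changes in all. This proves Theorem~\ref{thm:inc}.

\section{Fully dynamic bipartite matching}
Let $G$ be a bipartite graph on the node set $V$, with its edges directed from
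left to right. We keep its adjacency matrix $\beta_1$-prepared, so an update
takes time $\Ot(n^{3/4})$. It remains to compute a maximum matching from
scratch in time $\Ot(n^2/h_0)$.

Given a matching $M$, let $D$ be $G$ together with a right-to-left arc for each
edge of $M$. The augmenting paths are the paths of $D$ from free left nodes to
free right nodes, and there are $\mu(G)-|M|$ node-disjoint ones. We will find
$\Ot(n)$ arcs of $D$ that contain many disjoint augmenting paths.

For a large integer constant $c$, set
\[
 L=2\lceil\log_2n\rceil,\quad R=cL^2,\quad \eta=\frac1{64R},\quad
 \sigma=8RL^2,\quad \kappa=\frac{8\sigma L}{\eta}.
\]
The numbers $L,R,1/\eta,\sigma,\kappa$ are polylogarithmic. Further, set
\[
 w=\beta_0^5,\qquad H=\lceil128\kappa Ln/w\rceil .
\]
Then $h_0\le\beta_0\le w$ and $w^3\le h_1$. We assume that $n$ is large enough
that $H<2^L$.

\subsection{A graph construction}
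\begin{definition}
A \emph{layout of depth $i$} consists of a linear order of $V$, a \emph{level}
in $\{0,\ldots,i\}$ for every node, and for every $j<i$ a partition
$\mathcal I_j$ of $V$ into intervals of the order. We require the following: if
an arc of $D$ goes backward in the order, and the larger level of its endpoints
is $j<i$, then both endpoints lie in one interval of $\mathcal I_j$.

The nodes of level $i$ are the \emph{terminals} and form the set $T$. For $j<i$
and $I\in\mathcal I_j$, the nodes of level $j$ in $I$ form a \emph{group} of
level $j$.
\end{definition}
Any order gives a layout of depth $0$, in which every node is a terminal. All
our layouts have depth at most $L$.

For $C\subseteq V$, the graph $D^+[C]$ extends the induced graph $D[C]$ as
follows.
\begin{itemize}
\item Every nonterminal $v\in C$ gets a \emph{port} $\hat v$, with arcs
$v\to\hat v$ and $\hat v\to v$.
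\item For all distinct $u,v\in C$ in the same group there is an arc
$\hat u\to\hat v$, called a \emph{jump}. It has the level of the group.
\end{itemize}
Order the nodes of $D^+[C]$ as in the layout, with $\hat v$ directly after $v$.
The \emph{span} of an arc is the distance between the positions of its
endpoints, and the span of a path is the sum over its arcs. For node lengths
$\ell$, we write $\ell(P)$ for the sum over all nodes of $P$. If $v$ is a
terminal, $\ell(\hat v)$ is read as $0$.

\begin{lemma}\label{lem:short}
Let $\ell$ be nonnegative lengths on the nodes of $D^+[C]$, and let $P$ be a
path of $D[C]$ with at most $\kappa$ terminals. Then $D^+[C]$ has a path $P'$
with the same ends, span at most $32\kappa Ln$, and
$\ell(P')\le\sum_{v\in P}(\ell(v)+\ell(\hat v)/\kappa)$.
\end{lemma}
\begin{proof}
Consider the groups one at a time. Suppose that the current path has more than
$2\kappa$ nodes of the group. Among the first $\kappa$ of them choose $u$ with
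$\ell(\hat u)$ smallest, and choose $v$ among the last $\kappa$ in the same
way. Replace the subpath from $u$ to $v$ by the detour $u,\hat u,\hat v,v$. The
added length is at most $1/\kappa$ times the total length of the ports of these
$2\kappa$ nodes. Groups are disjoint, so the length bound follows. In the end
every group has at most $2\kappa$ nodes and one detour on $P'$.

We now sum the spans of the backward arcs of $P'$. Those at terminals
contribute at most $2\kappa\cdot2n$. Any other backward arc of $D$ has an
endpoint in a group whose interval $I$ contains both endpoints, and so has span
at most $2|I|$. A group thus accounts for at most $8\kappa|I|$, plus at most
$3|I|$ for its detour. The intervals of one level have total size $n$, so the
sum is at most $4\kappa n+11\kappa Ln\le15\kappa Ln$. The forward spans exceed
the backward spans by at most $2n$ in total.
\end{proof}

\subsection{Routing}
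The routing procedure gets a layout, a set $C\subseteq V$, and disjoint sets of
\emph{sources} and \emph{sinks} in $C$. It collects a multiset of
source-to-sink paths in $D^+[C]$. A source or sink is \emph{open} while it is
an end of fewer than $\sigma$ collected paths, and only open nodes are used as
ends. The \emph{load} of a node is the number of collected paths containing it.
Nodes of $C$ have capacity $\mathrm{cap}(v)=\kappa$ and ports have capacity
$1$. The length of a node or port is
\[
 \ell(v)=2^{\lfloor\mathrm{load}(v)/\mathrm{cap}(v)\rfloor}.
\]

For each \emph{scale} $a=0,1,\ldots$, cut the order of $D^+[C]$ into segments
of $2^aw$ nodes, the last one possibly shorter. Stop at the first scale that
has a single segment. The \emph{$a$-window} of $v$ is the union of its segment
and the adjacent segments. Every node has an integer label $d(v)$, initially
$0$. For every scale $a$, every $a$-window and every multiple $j$ of $2^a$ in
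$[0,H]$, we keep a witness oracle on the adjacency matrix of the window. Its
set consists of the nodes of the window with label at most $j$.

While some open source $v$ has $d(v)\le H$, we call $\Search(v)$ and collect
the path it returns, if any. The call $\Search(v)$ works as follows.
\begin{enumerate}
\item If $d(v)<\ell(v)$, go to step~4.
\item If $v$ is an open sink, return the path consisting of $v$.
\item For each scale $a$, let $j$ be $d(v)-\ell(v)$ rounded down to a multiple
of $2^a$, and use the oracle for $j$ and the $a$-window of $v$. As long as
$\Find(v)$ returns a node $v'$, call $\Search(v')$ repeatedly until $d(v')>j$.
If one of these calls returns a path, prepend $v$ and return it immediately.
\item Increase $d(v)$ by one, delete $v$ from the oracles whose sets it leaves,
and fail.
\end{enumerate}

\begin{lemma}\label{lem:route}
Suppose that the procedure collects $f$ paths. Then nodes of $C$ have load at
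most $\kappa L$ and ports have load at most $L$. Moreover, we can find a
partition $C=C_0\cup Z\cup C_1$ such that $C_0$ contains no open source, $C_1$
contains no open sink, no arc of $D$ goes from $C_1$ to $C_0$, and
\[
 |Z|\le\bigl(2f+|T\cap C|+w|C|/n\bigr)/\kappa .
\]
The total time is $\Ot(|C|n/h_0)$.
\end{lemma}
\begin{proof}
\emph{Loads.} A call at $v$ makes recursive calls only at nodes $v'$ with
$d(v')\le d(v)-\ell(v)$. Hence no node occurs twice on the stack, and by step~1
each path has length at most $H<2^L$ when it is collected. This gives the load
bounds. The lengths that $v$ had at the times it was used sum to at least
$\mathrm{cap}(v)(1+2+\cdots+\ell(v)/2)$, where $\ell(v)$ is its final length.
Therefore
\begin{equation}\label{eq:mwu}
 \sum_v\mathrm{cap}(v)(\ell(v)-1)\le fH .
\end{equation}

\emph{The cut.} Every open sink satisfies $d(v)\le\ell(v)$. Every arc $v\to v'$
with $v'$ in the $a$-window of $v$ satisfies
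\[
 d(v)\le\ell(v)+d(v')+2^a-1 .
\]
Indeed, lengths and labels never decrease, and $d(v)$ is increased only if
$d(v)<\ell(v)$ or if step~3 has established $d(v')>j\ge d(v)-\ell(v)-2^a+1$.
For an arc of span $x$, take the least $a$ with $2^aw\ge x$. Then its head is
in the $a$-window of its tail, and $2^a-1\le2x/w$. At the end every open source
has label $H+1$. So every path $P'$ from an open source to an open sink has
\begin{equation}\label{eq:long}
 \ell(P')+2\,\mathrm{span}(P')/w>H .
\end{equation}
For $v\in C$ put $y(v)=\frac2H(\ell(v)+\ell(\hat v)/\kappa)$, and add
$1/\kappa$ if $v$ is a terminal. Suppose that a path $P$ of $D[C]$ from an open
source to an open sink had $y(P)<1$. It would have fewer than $\kappa$
terminals, and Lemma~\ref{lem:short} would give a path with $\ell(P')<H/2$ and
$2\,\mathrm{span}(P')/w\le H/2$, contrary to~\eqref{eq:long}. Also,
by~\eqref{eq:mwu},
\[
 \sum_{v\in C}y(v)\le\frac2H\Bigl(\frac{fH}\kappa+2|C|\Bigr)
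 +\frac{|T\cap C|}\kappa\le\frac{2f+|T\cap C|+w|C|/n}{\kappa}.
\]
Let $\rho(v)$ be the least $y$-length of a path of $D[C]$ from an open source
to $v$, or $\infty$ if there is none. For $\theta\in(0,1)$ let
\[
 C_1=\{v:\rho(v)\le\theta\},\qquad Z=\{v:\rho(v)-y(v)\le\theta<\rho(v)\},
\]
and let $C_0$ be the rest. Open sources and out-neighbors of $C_1$ have
$\rho(v)-y(v)\le\theta$, and open sinks have $\rho(v)\ge1$, so the partition
has the required form. For a uniform $\theta$ the expected size of $Z$ is at
most $\sum_vy(v)$. We find the best $\theta$ by sorting.

To compute $\rho$ we use Dijkstra's algorithm. The lengths are on the nodes, so
a node gets its final value when it is first discovered. Thus one more oracle,
on the window of the last scale and holding the undiscovered nodes of $C$,
suffices. It receives $O(|C|)$ calls.

\emph{Time.} Consider an $a$-window with $N\le3\cdot2^aw$ nodes. We claim that
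an oracle on it with $t$ calls to $\Find$ can be run in time
$\Ot((N+t)2^aw/h_0)$.
\begin{itemize}
\item If $N<\beta_0^4$, we scan the row at each call, and $N\le w/h_0$.
\item If $\beta_0^4\le N\le n/w$, we $\beta_0$-prepare the matrix of the window
and use Lemma~\ref{lem:oracle}. All oracles of the window share the
preparation, which costs $\Ot(N^2\beta_0)=\Ot(Nn/h_0)$. Over all windows this
is $\Ot(|C|n/h_0)$.
\item Otherwise $N>n/w$, and we use Lemma~\ref{lem:oracle} with $\beta_1$ on
the matrix of $D^+[V]$, of which the window is an induced subgraph. No
preparation is needed: the arcs of $G$ are already prepared, and the matching
arcs, port arcs and jumps in a given rectangle can be listed in time $\Ot(n)$
plus their number. The cost is $\Ot((n+t)n/h_1)$, which is $\Ot((N+t)N/w)$
since $n<Nw$ and $w^3\le h_1$.
\end{itemize}
When $\Find(v)$ reports no neighbor, we record this and answer later calls for
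$v$ to that oracle in constant time. Each oracle then receives at most $N$
unsuccessful calls. A successful call in step~3 leads either to a deletion from
that oracle, which happens at most $N$ times, or to an arc of a collected path.
By the load bounds there are $\Ot(|C|)$ calls of the latter kind in total, each
costing $\Ot(n/h_0)$.

The $a$-windows have total size $O(|C|)$, and each has $O(H/2^a)$ oracles. So
each scale costs $\Ot(|C|Hw/h_0)=\Ot(|C|n/h_0)$. Finally, there are $O(|C|H)$
failing and $\Ot(|C|)$ successful calls to $\Search$, each with $O(\log n)$
further work. This adds $\Ot(|C|n/w)$.
\end{proof}

\subsection{Adding a level}
We now turn a layout of depth $i$ into one of depth $i+1$ with fewer terminals.
We split $V$ recursively into an ordered sequence of parts. Let $C$ be the
current set and $U=T\cap C$. If $|U|\le1$, then $C$ is a \emph{final part}.
Otherwise let $F$ be the real $U\times U$ identity matrix, and play up to $R$
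rounds:
\begin{enumerate}
\item Draw $r\in\{-1,1\}^U$ uniformly and let $x=Fr$. Let $U^-$ and $U^+$ be
the first and the last $\lfloor|U|/2\rfloor$ nodes when $U$ is sorted by $x$.
\item Run the routing procedure in $C$ from $U^-$ to $U^+$, and separately from
$U^+$ to $U^-$.
\item If one run collects fewer than $\sigma(|U^-|-\eta|U|)$ paths, end the
game. Replace $C$ by the sets $C_0,Z,C_1$ of that run, in this order. Call $Z$
a \emph{separator} and recurse on $C_0$ and $C_1$.
\item Otherwise add at most $2\eta\sigma|U|$ \emph{dummy} paths between the two
halves, so that every node of $U^-\cup U^+$ starts exactly $\sigma$ paths and
ends exactly $\sigma$ paths. A dummy path is just an ordered pair of nodes. Let
$\Pi[u,v]$ be the number of paths from $u$ to $v$ divided by $\sigma$, and let
$\Pi[u,u]=1$ for the middle node if $|U|$ is odd. Replace $F$ by
$\frac12(I+\Pi)F$.
\end{enumerate}
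The matrices $\Pi$ and $F$ are doubly stochastic, and $F$ is stored as a
product of sparse factors. If all $R$ rounds are completed, $C$ is a final part
and we \emph{store} the paths of its $2R$ runs.

\begin{lemma}\label{lem:mix}
With high probability, after every completed game all entries of $F$ are at
least $1/(2|U|)$.
\end{lemma}
\begin{proof}
This is the argument of Khandekar, Rao and Vazirani~\cite{KRV09}. Let $p_u$ be
row $u$ of $F$, let $\bar p$ be the uniform distribution, and let
$\Phi=\sum_u\|p_u-\bar p\|^2\le n$. Set $\Phi=0$ if the game ends early. By
convexity and the parallelogram law, a completed round decreases $\Phi$ by at
least $\frac14\sum_{u,v}\Pi[u,v]\,\|p_u-p_v\|^2$.

Let $\theta$ be a median of $x$, and let $\bar x=\langle\bar p,r\rangle$ be its
mean. Since $\Pi$ joins opposite halves,
\[
 \sum_{u,v}\Pi[u,v](x_u-x_v)^2\ge\sum_u(x_u-\theta)^2\ge\sum_u(x_u-\bar x)^2 .
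\]
The last sum has expectation $\Phi$ and is always at most $n\Phi$. By
Hoeffding's inequality, with probability at least $1-1/(2n)$ we have
$(x_u-x_v)^2\le O(L)\|p_u-p_v\|^2$ for all $u,v$. So each round decreases
$\Phi$ by $\Omega(\Phi/L)$ in expectation, however $\Pi$ is chosen. After $R$
rounds, Markov's inequality gives $\Phi\le1/(4n^2)$ with high probability.
Every entry is then within $1/(2n)$ of $1/|U|$.
\end{proof}

In a completed game, $F$ is the transition matrix of a random walk that goes
through the rounds in reverse. In each round it stays put with probability
$1/2$, and otherwise follows a random path of that round starting at its
current node. The middle node of a round always stays put. Let $F'[u,v]$ be the
probability that the walk from $u$ ends at $v$ and uses no dummy path. Call a
terminal \emph{bad} if its row sum or its column sum in $F-F'$ exceeds $1/8$.
These sums are computed with $O(R)$ sparse matrix-vector products. The other
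terminals in final parts are \emph{good}.

In the new layout, separator nodes and bad terminals get level $i+1$, and all
other levels are unchanged. We order the nodes by their part, final or
separator, and within a part by the old order. The parts form $\mathcal I_i$.
For $j<i$, each interval of $\mathcal I_j$ is replaced by its intersections
with the parts.

\begin{lemma}\label{lem:level}
The construction takes time $\Ot(n^2/h_0)$, stores $\Ot(n)$ arcs, and gives a
layout of depth $i+1$ with at most $|T|/2+w/4$ terminals.
\end{lemma}
\begin{proof}
Every arc from a later part to an earlier one has an endpoint in a separator.
So a backward arc with no endpoint of level $i+1$ lies within one part and was
backward before. If the larger level of its endpoints is $i$, that part is the
required interval. Otherwise the required interval is the intersection of that
part with the old one. Thus we have a layout.

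When step~3 applies, more than $\eta|U|$ sources and more than $\eta|U|$ sinks
are open. Hence $C_0$ and $C_1$ each have at most $(1-\eta)|U|$ terminals, and
games are played at no more than $L/\eta$ depths of the recursion. The sets at
one depth are disjoint, so the bounds on time and stored arcs follow from
Lemma~\ref{lem:route}. Since $2f\le\sigma|U|$ in every run, the separators have
total size at most
\[
 \frac L\eta\cdot\frac{2\sigma|T|+w}{\kappa}\le\frac{|T|+w}4 .
\]

In a completed game, start one unit of the walk at every node of $U$. In every
round each node holds one unit, so each path carries $1/(2\sigma)$. The entries
of $F-F'$ therefore sum to at most $R\eta|U|$. At most $16R\eta|U|=|U|/4$
terminals of $U$ are bad.
\end{proof}

Groups only shrink when further levels are added. So every jump of level $i$,
in any later layout, joins the ports of two good terminals from one final part
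of this construction. The next lemma lets us remove such jumps. In it we regard
a jump $\hat u\to\hat v$ as an artificial arc from $u$ to $v$. The \emph{jump
load} of a flow is the largest amount that any node sends or receives on jumps.

\begin{lemma}\label{lem:unfold}
Consider demands between pairs of good terminals, each pair lying in one final
part, in which every node sends at most $z$ and receives at most $z$. They can
be routed fractionally along the stored paths with load at most $\kappa z/L$ on
every node of $V$ and jump load at most $z/L$. All jumps used have level less
than $i$.
\end{lemma}
\begin{proof}
Let $u\ne v$ be good terminals of one final part. By Lemma~\ref{lem:mix},
\[
 \sum_{s\in U}\min\{F'[u,s],F'[s,v]\}\ge\frac12-\frac18-\frac18=\frac14 .
\]
We can thus send one unit from $u$ to $v$, through intermediate nodes $s$,
using at most four times the dummy-free walks that start at $u$ and four times
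those that end at $v$. Here, as above, one unit of the walk starts at every
node. All demands together use each walk with multiplier at most $8z$, so each
stored path carries at most $4z/\sigma$.

Final parts are disjoint, and each has $2R$ runs. By Lemma~\ref{lem:route} a
port gets load at most $2RL\cdot4z/\sigma=z/L$, and a node of $V$ gets at most
$\kappa$ times this bound. The paths were found in a layout of depth $i$, so
their jumps have level less than $i$.
\end{proof}

\subsection{Answering a query}
\begin{proof}[Proof of Theorem~\ref{thm:full}]
Start with $M=\emptyset$ and repeat the following $4\kappa L^2$ times.
\begin{enumerate}
\item Starting from depth $0$, build a layout of depth $L$ for the current $D$.
By Lemma~\ref{lem:level} it has at most $n/2^L+w/2\le w$ terminals.
\item Run the routing procedure in $V$ from the free left nodes to the free
right nodes, and store its $f$ paths.
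\item Replace $M$ by a maximum matching of the graph formed by $M$ and the
$\Ot(n)$ edges of $G$ on the paths stored in steps~1 and~2. The Hopcroft--Karp
algorithm~\cite{HK73} does this in time $\Ot(n^{3/2})$.
\end{enumerate}

Consider one repetition. By Lemma~\ref{lem:route}, every augmenting path meets
$Z$ or has an end that is not open. At most $2f/\sigma$ sources and sinks are
not open, so
\[
 \mu(G)-|M|\le2f/\sigma+(2f+2w)/\kappa\le f+w .
\]
The $f$ paths form a flow with node loads at most $\kappa L$ and jump load at
most $L$. For $i=L-1,\ldots,0$, replace the flow on jumps of level $i$ using
Lemma~\ref{lem:unfold}. This is done only in the analysis. Each replacement
multiplies the bound on the jump load by at most $1+1/L$, so the jump load
stays below $3L$. Each replacement therefore adds at most $3\kappa$ to the load
of a node.

We end with a flow of value $f$ on stored arcs of $D$, with node loads at most
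$4\kappa L$. By the integrality of maximum flow, these arcs contain at least
$f/(4\kappa L)$ node-disjoint augmenting paths. So while $\mu(G)-|M|-w$ is
positive, step~3 multiplies it by at most $1-1/(4\kappa L)$. After all
repetitions it is at most $ne^{-L}<1$, and hence $\mu(G)-|M|\le w$.

Finally, we search $D$ for single augmenting paths until none exists. Each
search uses one witness oracle with parameter $\beta_1$ for the unreached
nodes. At most $w+1$ searches are made, of total cost $\Ot(wn^2/h_1)$. The
whole query takes time $\Ot(n^2/h_0)$.
\end{proof}

\section{Lower bounds}
We restate the gadget of~\cite{Dah16} for an arbitrary directed graph $Q$ on a
node set $X$. For $x\in X$ create a left node $x^+$, a right node $x^-$ and the
edge $x^+x^-$. For each arc $x\to y$ add the edge $x^+y^-$. The $i$th
\emph{question} asks whether a set $S_i\subseteq X$ reaches a set
$T_i\subseteq X$. It has its own left node $s_i$ and right node $t_i$.

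In the incremental case we handle it in three steps:
\begin{enumerate}
\item Join $s_i$ to $x^-$ for all $x\in S_i$, and join $t_i$ to $y^+$ for all
$y\in T_i$.
\item Ask for the size of a maximum matching.
\item Attach a new leaf to $s_i$ and a new leaf to $t_i$.
\end{enumerate}
In the decremental case every $s_i$ and $t_i$ starts with its leaf and with the
edges for known supersets of $S_i$ and $T_i$. For question $i$ we delete the
surplus edges and the two leaf edges, make the query, and delete the remaining
edges at $s_i$ and $t_i$.

\begin{lemma}\label{lem:gadget}
If $p$ leaves are attached at the time of the $i$th query, then its answer is
$|X|+p+1$ if $S_i$ reaches $T_i$ in $Q$, and $|X|+p$ otherwise.
\end{lemma}
\begin{proof}
Some maximum matching contains all $p$ leaf edges. Remove their endpoints and
all isolated nodes. The edges $x^+x^-$ match every remaining node other than
$s_i$ and $t_i$. Augmenting paths from $s_i$ to $t_i$ correspond to paths of
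$Q$ from $S_i$ to $T_i$.
\end{proof}
The usual reduction from bipartite matching to flow produces a simple
unit-capacity graph and turns each edge update into one arc update. So the
construction applies to flow as well.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Theorems~\ref{thm:inc} and~\ref{thm:full}, (a) implies (d), (e) and (f), and
(d) implies (b) and (c). Conversely, given an OuMv instance, let $Q$ have an
arc from row $x$ to column $y$ whenever $A[x,y]=1$. Let $S_i$ and $T_i$ be the
supports of the $i$th pair of vectors, with all rows and all columns as the
known supersets. The construction has $O(N)$ nodes, $O(N^2)$ edges and updates,
and $N$ queries. So each of (b)--(f) solves OuMv in truly subcubic time, which
implies (a).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sparse}]
Take a directed graph with $m$ arcs and no isolated nodes. Color its nodes
uniformly at random from $\mathbb Z_k$, and keep the arcs that go from a color
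$j$ to color $j+1$. For each node $x$ of color $0$, redirect the arcs entering
$x$ to a new node $x'$. Call the result $Q$. If $x$ reaches $x'$, then $x$ lies
on a $k$-cycle. Conversely, a given $k$-cycle yields such a pair with
probability at least $k^{-k}$.

Ask the question $(\{x\},\{x'\})$ for every $x$ of color $0$. These sets are
known in advance, so both constructions have $O(m)$ edges and operations, and
$\Theta(m)$ nodes after padding. Amortized time $O(n^{1-\eps})$ per operation
would thus detect $k$-cycles in time $\Ot(m^{2-\eps})$ for every constant $k$.
\end{proof}

\end{document}
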